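\documentclass[11pt]{amsart}
\usepackage[margin=3.3cm]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cl}{Claim}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\lb}{\bar\lambda}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\Area}{Area}

\begin{document}

\title[]{Sharp inequalities between the first Laplace eigenvalues of the two-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the area of a Riemannian two-sphere is at most twice the area of the ellipsoid with semi-axes $\lambda_1^{-1/2},\lambda_2^{-1/2},\lambda_3^{-1/2}$. This strengthens Hersch's inequality, and equality holds for a two-parameter family of shapes. We then find the optimal relation between the first two eigenvalues. For every value of $\lambda_2/\lambda_1$, exactly one metric of unit area maximizes $\lambda_2$, and it is rotationally symmetric. It comes from a spheroid up to a critical ratio, and from a non-planar minimal sphere in an ellipsoid of $\R^4$ beyond that ratio.
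\end{abstract}

\maketitle

Let $(\Sigma,g)$ be a closed connected Riemannian surface. We call \emph{weight} a smooth function $\rho\geq 0$ on $\Sigma$ with finitely many zeros, and we set
$$ \lambda_k(\rho)=\inf_{\substack{V\subset \mathcal C^\infty(\Sigma)\\ \dim V=k+1}}\ \max_{f\in V\setminus\{0\}}\frac{\int_\Sigma|\nabla f|^2dA_g}{\int_\Sigma \rho f^2dA_g},\qquad \lb_k(\rho)=\lambda_k(\rho)\int_\Sigma\rho\, dA_g .$$
If $\rho>0$, the numbers $0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$ are the Laplace eigenvalues of the metric $\rho g$. They are continuous under uniform convergence of weights, and the $\lb_k$ are invariant under scaling. By uniformization, every metric on $\Sp$ is isometric to $\rho g_0$, where $g_0$ is the round metric.

The supremum of each single eigenvalue on the sphere is known: $\sup\lb_k=8\pi k$. This is due to Hersch \cite{He} for $k=1$, to Nadirashvili \cite{Na} and Petrides \cite{P1} for $k=2$, and to \cite{KNPP} in general. We refer to \cite{Mo,Pi} for recent progress on tori. Much less is known about the way in which the eigenvalues constrain each other:
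\begin{itemize}
\item Hersch \cite{He} proved that
\begin{equation}\label{eq:hersch}
\frac1{\lb_1}+\frac1{\lb_2}+\frac1{\lb_3}\geq\frac{3}{8\pi},
\end{equation}
with equality only for round metrics. Yang and Yau \cite{YY} extended this to branched covers of $\Sp$.
\item Petrides \cite{P2} showed that minimizers of monotone functions of eigenvalues are given by minimal surfaces in ellipsoids. In \cite{P3} he applied this to combinations of $\lb_1$ and $\lb_2$ on $\Sp$. When $\lb_2$ has a large coefficient, he obtained embedded non-planar minimal spheres in elongated ellipsoids of $\R^4$.
\item Non-planar minimal spheres in such ellipsoids were also constructed by min-max methods by Haslhofer and Ketover \cite{HK}, and by bifurcation by Bettiol and Piccione \cite{BP}.
\end{itemize}
These works leave open the optimal constants, the symmetry and uniqueness of the optimal metrics, and the place where they cease to be planar. To our knowledge, the maximum of $\lb_2$ for a prescribed ratio $\lambda_2/\lambda_1$ was known only for the ratio $1$. We solve this problem for all ratios.

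Our starting point is an idea of Petrides \cite{P4} for the Steklov problem. He equips each ellipse with the weight that makes the coordinates eigenfunctions. These \emph{critical ellipses} are equality cases of an inequality of Hersch, Payne and Schiffer \cite{HPS} until two of their eigenvalues cross, and non-planar surfaces take over after the crossing. For the Laplacian the corresponding objects are the ellipsoids
$$\E(\lambda)=\{x\in\R^3:\ \lambda_1x_1^2+\lambda_2x_2^2+\lambda_3x_3^2=1\},$$
with the conformal metric $g_\lambda$ for which $x_i$ is an eigenfunction of eigenvalue $\lambda_i$ (see Section \ref{sec1}). Our first result is the inequality of which they are the equality cases. We write $|\cdot|$ for Euclidean area.

\begin{theo}\label{theo:three}
Let $(\Sigma,g)$ admit a conformal branched covering of degree $d$ onto $\Sp$, and let $\lambda=(\lambda_1,\lambda_2,\lambda_3)$ be its first three nonzero eigenvalues. Then
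\begin{equation}\label{eq:three}
\Area(\Sigma,g)\leq 2d\,|\E(\lambda)|.
\end{equation}
For $\Sigma=\Sp$ and $d=1$, equality holds if and only if $(\Sp,g)$ is isometric to $(\E(\lambda),g_\lambda)$. Every triple $0<\lambda_1\leq\lambda_2\leq\lambda_3$ with $\lambda_3/\lambda_1$ close enough to $1$ occurs in such an equality case.
\end{theo}

The area of $\E(\lambda)$ is at most half the Dirichlet integral of its linear parametrization by $\Sp$, that is $|\E(\lambda)|\leq\frac{4\pi}{3}\sum\lambda_i^{-1}$. So \eqref{eq:three} implies \eqref{eq:hersch} and its extension in \cite{YY}. In the equality cases, $\lb_1\lb_2\lb_3=8|\E(\lambda)|^3\lambda_1\lambda_2\lambda_3$. By the isoperimetric inequality in $\R^3$, this exceeds $(8\pi)^3$ unless $\E(\lambda)$ is round. Thus the round metric is not even a local maximum of $\lb_1\lb_2\lb_3$.

Inequality \eqref{eq:three} is strict for very eccentric spectra. For the first two eigenvalues we determine the optimal bound in that range as well. For $q\geq1$, let
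$$ M_q=\{(u,\zeta,v)\in\R\times\mathbb C\times\R:\ u^2/q+|\zeta|^2+v^2=1\}.$$
A \emph{minimal sphere of revolution} is a conformal minimal immersion $\Sp\to M_q$ which reads
\begin{equation}\label{eq:rev}
\Phi(t,\theta)=\big(u(t),\,r(t)e^{i\theta},\,v(t)\big),\qquad r>0,
\end{equation}
on the cylinder $\R\times\mathbb S^1$, identified conformally with $\Sp$ minus its poles. The \emph{planar} one is the spheroid $\{v=0\}=\E(1/q,1,1)$. In Proposition \ref{prop:spheroid} we define a number $q_c>1$, the ratio at which two eigenvalues of the spheroid cross.

\begin{theo}\label{theo:spheres}
Let $q>1$. A minimal sphere of revolution in $M_q$ for which $v$ has exactly two zeros exists if and only if $q>q_c$. Its image $S_q$ is unique up to the reflection $v\mapsto-v$. It is embedded, has Morse index $2$ and nullity $2$, depends smoothly on $q$, and converges to the planar sphere as $q\downarrow q_c$.
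\end{theo}

The bifurcation at $q_c$ was found in \cite{BP}. What is new is that the branch never turns back and that there is no other solution of this type. We let $S_q$ be the planar sphere for $1\leq q\leq q_c$. For all $q\ge1$, we denote by $g_q$ the metric associated to $S_q$ in Section \ref{sec1}, and we set $\Lambda(q)=2|S_q|$. In particular,
$$\Lambda(1)=8\pi,\qquad \Lambda(q)=4\pi\left(1+\frac{q\arctan\sqrt{q-1}}{\sqrt{q-1}}\right)\quad\text{for }1<q\leq q_c .$$

\begin{theo}\label{theo:two}
Every Riemannian metric $g$ on $\Sp$ satisfies
\begin{equation}\label{eq:two}
\lb_2(g)\leq\Lambda\big(\lambda_2(g)/\lambda_1(g)\big).
\end{equation}
For each $q\geq1$, the metric $g_q$ has $\lambda_2/\lambda_1=q$. Up to isometry and scaling, it is the only metric with this ratio for which \eqref{eq:two} is an equality. The function $\Lambda$ is continuous and increases from $8\pi$ to $16\pi$, while $\Lambda(q)/q$ decreases.
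\end{theo}

As a consequence, for every function $F$ which is nonincreasing in both variables,
$$\inf_g F\big(\lb_1(g),\lb_2(g)\big)=\inf_{q\geq1}F\big(\Lambda(q)/q,\Lambda(q)\big).$$
For three eigenvalues, we do not determine the optimal bound outside the range where \eqref{eq:three} is attained.

Theorem \ref{theo:three} is proved by Hersch's method \cite{He}, with the critical ellipsoid in place of the round sphere as a target. For the other two theorems we classify all critical metrics. We compare the Morse index of a harmonic map with the number of small eigenvalues, as Karpukhin does in \cite{Ka}, and we add the M\"obius directions to the count. The count turns out to be exact, which gives both symmetry and nondegeneracy. Uniqueness then follows by continuation in $q$ from the crossing point. Applying Cheng's nodal theorem to the Jacobi functions of Killing fields, and continuing a family of nondegenerate spheres, are ideas which we borrow from Daniel and Mira \cite{DM}.

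Section \ref{sec1} describes the critical ellipsoids and their first crossing. Section \ref{sec2} contains the proof of Theorem \ref{theo:three}. In Section \ref{sec3} we show that critical metrics are rotationally symmetric. Theorems \ref{theo:spheres} and \ref{theo:two} are proved in Sections \ref{sec4} and \ref{sec5}. Throughout, $\Delta=\operatorname{div}\nabla$, and integrals on $\Sp$ are taken with respect to $g_0$ unless another measure is indicated.

\section{Critical ellipsoids}\label{sec1}

Let $A$ be a positive diagonal matrix. A map $\Phi$ from $\Sp$ to the ellipsoid $\{\langle Ax,x\rangle=1\}$ is harmonic if $\Delta\Phi$ is normal to the ellipsoid, that is, if
\begin{equation}\label{eq:harm}
-\Delta\Phi=\rho\,A\Phi
\end{equation}
for some function $\rho$. Applying $\Delta$ to $\langle A\Phi,\Phi\rangle=1$, and integrating \eqref{eq:harm} against $\Phi$, we get
\begin{equation}\label{eq:rho}
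\rho=\frac{\langle A\nabla\Phi,\nabla\Phi\rangle}{|A\Phi|^2},\qquad \int_{\Sp}\rho=\int_{\Sp}|\nabla\Phi|^2 .
\end{equation}
A nonconstant harmonic map from $\Sp$ is a branched conformal minimal immersion. Hence $\rho$ is a weight whose zeros are the branch points, and $\int\rho$ is twice the area of $\Phi$. We call $\rho g_0$ the metric \emph{associated} to $\Phi$. By \eqref{eq:harm}, each nonzero coordinate of $\Phi$ is an eigenfunction of this metric, and its eigenvalue is the corresponding entry of $A$.

A conformal diffeomorphism $\Sp\to\E(\lambda)$ is harmonic, and $g_\lambda$ is by definition its associated metric. Such metrics also appear in \cite{P3}. Note that $\Area(g_\lambda)=2|\E(\lambda)|$.

We will use the following standard facts about a rotationally symmetric weight. The eigenvalues of the invariant eigenfunctions are simple, and we denote them by $0=\mu_0<\mu_1<\mu_2<\cdots$. An eigenfunction of $\mu_j$ has exactly $j$ zeros in $t\in\R$, all simple, and does not vanish at the poles. The other eigenfunctions come in pairs $f(t)\cos m\theta$, $f(t)\sin m\theta$ with $m\geq1$. For a given $m$, the lowest eigenvalue is the only one with $f>0$, and it increases strictly with $m$.

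\begin{prop}\label{prop:spheroid}
Let $\mu_2(q)$ be the eigenvalue $\mu_2$ of the critical spheroid $\E(1/q,1,1)$, $q\geq1$. Then $\mu_2'(q)<0$, and there is a unique $q_c>1$ such that $\mu_2(q_c)=1$. The first three nonzero eigenvalues of the spheroid are $1/q,1,1$ if and only if $q\leq q_c$.
\end{prop}

\begin{proof}
We parametrize the spheroid by $(\sqrt q\,z,\sqrt{1-z^2}\,e^{i\theta})$ and set $N=q(1-z^2)+z^2$. The induced metric is $N(1-z^2)^{-1}dz^2+(1-z^2)d\theta^2$. The Rayleigh quotient of a function $f(z)$ is
\begin{equation}\label{eq:SL}
\frac{\int_{-1}^1 (1-z^2)N^{-1/2}f'^2\,dz}{\int_{-1}^1 q(N+1)N^{-3/2}f^2\,dz}.
\end{equation}
Here the density in the denominator is determined by the fact that $z$ has eigenvalue $1/q$, since $-\big((1-z^2)N^{-1/2}\big)'=(N+1)N^{-3/2}z$.

The coefficient in the numerator has negative $q$-derivative for $|z|<1$. The one in the denominator has logarithmic $q$-derivative
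$$\frac1q-\frac{1-z^2}{N}\left(\frac32-\frac N{N+1}\right)\geq0,$$
because $N\geq1$ and $N\geq q(1-z^2)$. Therefore $\mu_2'<0$. We have $\mu_2(1)=3$. Testing \eqref{eq:SL} on the span of $1,z,z^2$ gives $\mu_2(q)=O(q^{-1/2})$. This proves that $q_c$ exists and is unique.

Finally, $z$ has one zero, so that $\mu_1=1/q$. Since $\sqrt{1-z^2}>0$, the lowest eigenvalue with $m=1$ is $1$. The last assertion follows.
\end{proof}

\section{An inequality on the first three eigenvalues}\label{sec2}

In this section we prove Theorem \ref{theo:three}. The coordinate planes cut $\E(\lambda)$ into eight triangles with right angles. We map the positive octant of $\Sp$ conformally onto the positive octant of $\E(\lambda)$, vertex to vertex, and we extend this map by reflection. We obtain a conformal diffeomorphism $\Theta:\Sp\to\E(\lambda)$. It commutes with the group $\Gamma\simeq\mathbb Z_2^3$ of sign changes of the coordinates, and $\Theta_i(x)$ has the sign of $x_i$. Let $G$ be the six-dimensional group of all conformal diffeomorphisms of $\Sp$, orientation preserving or not.

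\begin{cl}\label{cl:balance}
Let $m_0$ be a nonzero finite positive measure on $\Sp$ without atoms, and let $m_1,m_2$ be finite signed measures. There is $\gamma\in G$ such that
$$\int_{\Sp}\Theta_i\circ\gamma\ dm_j=0\qquad\text{for }0\leq j<i\leq3.$$
\end{cl}

\begin{proof}
Let $x_0=1$. For $s\in[0,1]$ we set $\Theta^s=(1-s)\Theta+s\,\mathrm{id}$ and $m_j^s=(1-s)m_j+s\,x_j\,dA_{g_0}$. By the sign property, $\Theta^s$ does not vanish. We define
$$F^s:G\to\R^6,\qquad F^s(\gamma)=\Big(\int\Theta^s_i\circ\gamma\ dm^s_j\Big)_{0\leq j<i\leq3}.$$
The group $\Gamma$ acts freely on $G$ by left composition, and $F^s$ is equivariant for an action of $\Gamma$ on $\R^6$ by sign changes. So $F^s$ is a section of a vector bundle of rank six over the six-manifold $\Gamma\backslash G$.

Suppose that $\gamma_k$ leaves every compact subset of $G$ and that $s_k\to s$. Along a subsequence, $\gamma_k$ converges to a constant $p$ outside one point. The components of $F^{s_k}(\gamma_k)$ with $j=0$ then tend to $m_0^s(\Sp)\,\Theta^s(p)\neq0$. Thus the zeros of all the $F^s$ lie in a fixed compact set, and their number modulo $2$ is a homotopy invariant.

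Let us count them for $s=1$. The condition $\int\gamma\,dA_{g_0}=0$ means that $\gamma\in O(3)$. The three remaining conditions say that this orthogonal matrix is triangular, so that $\gamma\in\Gamma$. Hence there is one zero in $\Gamma\backslash G$. The differential of $F^1$ at the identity sends the conformal field $a-\langle a,x\rangle x+Bx$, with $B$ skew-symmetric, to $\big(\frac{8\pi}3a,\frac{4\pi}3(B_{ij})_{j<i}\big)$. So this zero is nondegenerate, and $F^0$ has a zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:three}]
Let $\varpi:\Sigma\to\Sp$ be the covering. Let $f_0=1$, $f_1$, $f_2$ be orthogonal eigenfunctions for $\lambda_0,\lambda_1,\lambda_2$. We apply Claim \ref{cl:balance} to $m_j=\varpi_*(f_j\,dA_g)$ and set $\phi=\Theta\circ\gamma\circ\varpi$. Then $\phi_i$ is orthogonal to $f_0,\dots,f_{i-1}$. Since $\phi$ is conformal of degree $d$ with values in $\E(\lambda)$,
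$$\Area(\Sigma,g)=\sum_{i=1}^3\lambda_i\int_\Sigma\phi_i^2\,dA_g\leq\sum_{i=1}^3\int_\Sigma|\nabla\phi_i|_g^2\,dA_g=2d\,|\E(\lambda)|.$$
If equality holds, then $-\Delta_g\phi_i=\lambda_i\phi_i$ for each $i$. For $d=1$, a comparison with \eqref{eq:harm} shows that $g=\phi^*g_\lambda$. The converse holds because $\Area(g_\lambda)=2|\E(\lambda)|$.

For $\lambda=(1,1,1)$, the nonzero spectrum of $g_\lambda$ begins with $1,1,1,3$. For nearby $\lambda$ there are thus exactly three nonzero eigenvalues below $2$, and they are those of $x_1,x_2,x_3$. The last assertion follows by scaling.
\end{proof}

\section{Symmetry of critical metrics}\label{sec3}

Let $q>1$. We say that a weight $\rho$ on $\Sp$ is \emph{critical with ratio $q$} if $\lambda_1(\rho)=1/q$, $\lambda_2(\rho)=1$, and there is a map $\Phi=(u,\Psi):\Sp\to\R\times\R^n$, $n\geq1$, with the following properties:
\begin{itemize}
\item $u$ spans the eigenspace $E_1$ of $\lambda_1$;
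\item the components of $\Psi$ are linearly independent elements of the eigenspace $E_2$ of $\lambda_2$;
\item $u^2/q+|\Psi|^2=1$.
\end{itemize}
Then $\Phi$ is a nonconstant solution of \eqref{eq:harm} with $A=\operatorname{diag}(1/q,1,\dots,1)$. The aim of this section is the following result.

\begin{prop}\label{prop:sym}
Let $\rho$ be critical with ratio $q$. Up to a conformal change of variables, $\rho g_0$ is associated to a minimal sphere of revolution in $M_q$. Either this sphere is planar and $q\leq q_c$, or $v$ has exactly two zeros.
\end{prop}

A harmonic map from $\Sp$ to a closed curve is constant, so that $n\geq2$. Moreover, $0$ is the third eigenvalue of the Schr\"odinger operator $-\Delta-\rho$, which has exactly two negative eigenvalues. On the sphere, the third eigenvalue of such an operator has multiplicity at most three \cite{HHN,BH}. Hence
$$2\leq n\leq\dim E_2\leq3 .$$

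For $V=(V_0,V'):\Sp\to\R\times\R^n$, we set
$$Q(V)=\int_{\Sp}|\nabla V|^2-\rho\langle AV,V\rangle .$$
We call $V$ a \emph{variation} if $\langle V,A\Phi\rangle=0$. On variations, $Q$ is the second variation of the energy $\frac12\int|\nabla\Phi|^2$. We write $\mathcal K=E_1\times E_2^n$, and we note that $Q$ vanishes on $\mathcal K$.

\begin{cl}\label{cl:count}
If $Q\leq0$ on a finite-dimensional space $\mathcal W$ of variations, then
$$\dim\mathcal W\leq1+2n+\dim(\mathcal W\cap\mathcal K).$$
\end{cl}

\begin{proof}
Assume that $V\in\mathcal W$ satisfies the $1+2n$ linear conditions
$$\int\rho V_0=0,\qquad\int\rho V'=0,\qquad\int\rho\,uV'=0 .$$
By the variational characterization of $\lambda_1$ and $\lambda_2$, we have $Q(V)\geq0$, with equality only if $V\in\mathcal K$. Since $Q(V)\leq0$, equality holds.
\end{proof}

Let $b$ be the number of branch points of $\Phi$, counted with multiplicity. Let $\mathcal T$ be the space of variations $d\Phi(X)$, where $X$ is a meromorphic vector field whose poles are bounded by the branching divisor. These variations are smooth, and $\dim_\R\mathcal T=6+2b$. Away from the branch points, $X$ generates conformal maps, which preserve harmonicity. Hence the elements of $\mathcal T$ are Jacobi fields: they are $Q$-orthogonal to all variations. We set $k=\dim(\mathcal T\cap\mathcal K)$.

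\begin{cl}\label{cl:killing}
If $d\Phi(X)\in\mathcal T\cap\mathcal K$, then $X$ is a Killing field of $\rho g_0$ away from the branch points. Moreover, $k\leq1$.
\end{cl}

\begin{proof}
Let $V=d\Phi(X)$. Differentiating \eqref{eq:harm} along the conformal field $X$ gives
$$-\Delta V=\rho AV+\operatorname{div}(\rho X)\,A\Phi .$$
Since $V\in\mathcal K$, we get $\operatorname{div}(\rho X)=0$. So $X$ preserves both the conformal structure and the area form of $\rho g_0$, and it is a Killing field.

Next, $Xu\in E_1=\R u$, so that $X$ is tangent to the nodal set of $u$. Fix a regular arc of this set which avoids the branch points. Along this arc, the Killing field $X$ is a constant multiple of the unit tangent vector. This constant determines $X$, because $X$ is meromorphic.
\end{proof}

When $n=3$, $\Phi$ is a branched minimal sphere in $M_q$. It has a smooth unit normal $\nu$, and the second variation of its area is
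$$\mathcal A(f)=\int_{\Sp}\Big(|\nabla f|^2-\big(|\mathrm{II}|^2+\Ric(\nu,\nu)\big)f^2\Big)dA,$$
computed in the induced metric. We denote by $\ind$ and $\nul$ the index and the nullity of $\mathcal A$. Since $\Ric>0$, we have $\ind\geq1$. We use the comparison of Ejiri and Micallef \cite{EM} in genus zero: there is a linear map $f\mapsto V_f$ such that $V_f$ is a variation with normal part $f\nu$ and
\begin{equation}\label{eq:EM}
Q(V_f)=\mathcal A(f).
\end{equation}
(The tangential part of $V_f$ is chosen to keep the map conformal to first order. This is a $\bar\partial$-equation in a line bundle of degree $2+b$ over $\Sp$, and it is always solvable.) For $a\in\R^3$, the Killing field $(0,a\times\Psi)$ of $M_q$ gives a function
$$\psi_a=\langle\nu,(0,a\times\Psi)\rangle\in\ker\mathcal A .$$
If $b=0$ and $\psi_a=0$, this Killing field is tangent to the surface, and so it belongs to $\mathcal T\cap\mathcal K$. Therefore
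\begin{equation}\label{eq:psi}
\dim\{\psi_a:\ a\in\R^3\}\geq3-k\qquad\text{if }n=3\text{ and }b=0 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:sym}]
\mbox{}

\medskip\noindent\textbf{Step 1:} We have $b=0$ and $k=1$.

\medskip
If $n=2$, Claim \ref{cl:count} with $\mathcal W=\mathcal T$ gives $6+2b\leq5+k$, and we conclude by Claim \ref{cl:killing}.

Let $n=3$. We take for $\mathcal W$ the sum of $\mathcal T$ and of the fields $V_f$, where $f$ runs over a maximal subspace on which $\mathcal A$ is negative definite. By \eqref{eq:EM}, $Q\leq0$ on $\mathcal W$, and $Q$ vanishes only on $\mathcal T$. Thus
$$\ind+6+2b\leq7+k .$$
Since $\ind\geq1$ and $k\leq1$, we get $b=0$.

Assume by contradiction that $k=0$. Then $\ind=1$. By \eqref{eq:psi}, the $\psi_a$ form a three-dimensional space of second eigenfunctions of the Jacobi operator. Let $p$ be a maximum point of $u$. If $\Psi(p)=0$, all the $\psi_a$ vanish at $p$. If $\Psi(p)\neq0$, the surface is tangent at $p$ to the level set $\{u=u(p)\}$ of $M_q$. This level set is an orbit of the rotations, so again all the $\psi_a$ vanish at $p$. Hence some $\psi_a\not\equiv0$ vanishes at $p$ together with its gradient. At least four nodal arcs of $\psi_a$ then meet at $p$, so that $\psi_a$ has at least three nodal domains on the sphere \cite{Ch}. This contradicts Courant's theorem.

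\medskip\noindent\textbf{Step 2:} Separation of variables.

\medskip
By Step 1 and Claim \ref{cl:killing}, $\rho g_0$ is a smooth metric with a nonzero Killing field. After a conformal change of variables, $\rho$ is rotationally symmetric. Since $\lambda_1$ is simple, $u=u(t)$ and $\mu_1=1/q$. There is no other eigenvalue in $(0,1)$. So $E_2$ can only contain the lowest pair $r(t)\cos\theta$, $r(t)\sin\theta$ with $m=1$, where $r>0$, and an eigenfunction $v(t)$ of $\mu_2$. It does contain the pair, because $n\geq2$.

The function $|\Psi|^2=1-u^2/q$ is a nonnegative quadratic form of rank $n$ in $r\cos\theta$, $r\sin\theta$, $v$, and it does not depend on $\theta$. Hence this form is $\beta\,(r^2\cos^2\theta+r^2\sin^2\theta)+\gamma v^2$ with $\beta>0$ and $\gamma\geq0$. After rescaling $r$ and $v$ and applying an orthogonal transformation to $\Psi$, the map $\Phi$ has the form \eqref{eq:rev}. If $n=3$, then $v$ has exactly two zeros. If $n=2$, then $\Phi$ is a conformal diffeomorphism onto the spheroid, and $q\leq q_c$ by Proposition \ref{prop:spheroid}.
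\end{proof}

\section{Proof of Theorem \ref{theo:spheres}}\label{sec4}

For $q>1$, let $\mathcal S_q$ be the set of images of the minimal spheres of revolution in $M_q$ for which $v$ has exactly two zeros and is positive at the poles. Since $v$ has the same nonzero sign at both poles, the last condition only fixes the reflection $v\mapsto-v$. To let $q$ vary, we identify $M_q$ with the unit sphere of $\R^4$ through $u=\sqrt q\,z$. The metric of $M_q$ becomes
\begin{equation}\label{eq:Gq}
q\,dz^2+|d\zeta|^2+dv^2 .
\end{equation}

\medskip\noindent\textbf{Step 1:} A sphere in $\mathcal S_q$ is embedded. Its associated weight is critical with ratio $q$ and $n=3$, and satisfies $\mu_1=1/q$ and $\mu_2=1$.

\medskip\noindent\textbf{Proof of Step 1:} The function $v$ has eigenvalue $1$ and two zeros, so that $\mu_2=1$. If $u\equiv0$, then $\Phi$ would be a diffeomorphism onto the round sphere $\{u=0\}$, and $v$ would have a single zero. So $u$ is an invariant eigenfunction with eigenvalue in $(0,1)$. Hence $\mu_1=1/q$, and $u$ has exactly one zero. Since $r>0$, the lowest eigenvalue with $m=1$ is $1$. This proves that $\lambda_1=1/q$ and $\lambda_2=\lambda_3=\lambda_4=1$.

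By \eqref{eq:harm}, $u''$ has the sign of $-u$, which changes exactly once. Also, $u'\to0$ as $t\to\pm\infty$. So $u$ is strictly monotone, and the sphere is embedded.

\medskip\noindent\textbf{Step 2:} A sphere in $\mathcal S_q$ has $\ind=\nul=2$, and $\ker\mathcal A$ contains no nonzero invariant function.

\medskip\noindent\textbf{Proof of Step 2:} We first show that $\ind\geq2$. We write $M_q$ as a warped product $ds^2+h(s)^2g_0$, where $h=|\Psi|$ and $s$ increases with $u$. The radial curvature $\kappa=-h''/h$ is positive. The smooth field $Y=h\,\partial_s$ satisfies $\nabla Y=h'\,\mathrm{Id}$, so it is conformal. The variation of the mean curvature under its flow gives, for $w=\langle Y,\nu\rangle$ and in the induced metric,
$$\Delta w+\big(|\mathrm{II}|^2+\Ric(\nu,\nu)\big)w=-2\,\nu(h')=2\kappa w .$$
Therefore $\mathcal A$ is negative on the restriction of $w$ to each of its nodal domains, and it suffices to show that $w$ changes sign.

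At the poles $v\neq0$, so $w$ has the sign of the $u$-component of $\nu$. In the space with coordinates $(u,r,v)$, the normal $\nu$ is a positive multiple of $(u/q,r,v)\times T$, where $T$ is the unit tangent of the profile curve. At the two poles, $r=0$ and $T=(0,1,0)$, respectively $T=(0,-1,0)$. The $u$-component of this product is thus $-v$ at one pole and $v$ at the other. As $v>0$ at both poles, $w$ changes sign.

Next we show that the variations which belong to $\mathcal K$ form a space of dimension three. Such a variation is $V=(cu,B\Psi)$ for a number $c$ and a $3\times3$ matrix $B$, with $cu^2/q+\langle B\Psi,\Psi\rangle=0$. The dependence on $\theta$ forces the symmetric part of $B$ to be $\operatorname{diag}(\beta,\beta,\gamma)$. Hence
$$c\,u^2/q+\beta r^2+\gamma v^2=0 .$$
At a pole, we see that $c$ and $\gamma$ have opposite signs or both vanish. At a zero of $v$ where $u\neq0$, we get the same for $c$ and $\beta$. So $\beta$ and $\gamma$ have the same sign or both vanish. Evaluating at the zero of $u$ gives $\beta=0$, and then $c=\gamma=0$. Thus $B$ is skew-symmetric, as claimed.

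We now apply Claim \ref{cl:count} to the sum of $\mathcal T$ and of the fields $V_f$, where $f$ runs over the sum of the nonpositive eigenspaces of the Jacobi operator. This gives
$$\ind+\nul+6\leq7+3 .$$
By \eqref{eq:psi} and Claim \ref{cl:killing}, the $\psi_a$ span a space of dimension at least two. Hence $\ind=\nul=2$, and the $\psi_a$ span $\ker\mathcal A$. They have the form $\psi(t)\cos(\theta-\theta_0)$, which completes the step.

\medskip\noindent\textbf{Step 3:} Let $q_j\to q\in[1,\infty)$ and $S_j\in\mathcal S_{q_j}$. Then $q>1$. A subsequence of $(S_j)$ converges smoothly, either to an element of $\mathcal S_q$, or to the planar sphere. In the second case $q=q_c$.

\medskip\noindent\textbf{Proof of Step 3:} Let $\Phi_j$ be parametrizations of the form \eqref{eq:rev}, with weights $\rho_j$. We translate $t$ so that the hemispheres $\{t<0\}$ and $\{t>0\}$ have the same mass for $\rho_j$. By \eqref{eq:hersch}, $\int\rho_j=q_j\lb_1(\rho_j)\leq8\pi q_j$. So a subsequence of the measures $\rho_jdA_{g_0}$ converges weakly.

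Suppose that the limit has an atom, of mass $\delta>0$. By symmetry it lies at a pole. Let $\chi$ be a logarithmic cut-off function which equals $1$ near this pole and vanishes on the opposite hemisphere. Both hemispheres have mass at least $\delta-o(1)$, so that
$$\min_{c\in\R}\int\rho_j(\chi-c)^2\geq\delta/2-o(1).$$
Since $\int|\nabla\chi|^2$ can be taken arbitrarily small, we get $\lambda_1(\rho_j)\to0$. This contradicts $\lambda_1(\rho_j)=1/q_j$.

Thus there is no atom. By \eqref{eq:rho}, $|\nabla\Phi_j|^2\leq C\rho_j$. The small energy estimate of Sacks and Uhlenbeck \cite{SU} shows that a subsequence of $(\Phi_j)$ converges smoothly to a harmonic map $\Phi=(u,re^{i\theta},v)$, with $r\geq0$. This map is not constant, since otherwise $\rho_j\to0$ uniformly and $\lambda_1(\rho_j)\to\infty$. Its weight satisfies $\mu_1=1/q$ and $\mu_2=1$. These eigenvalues are distinct, so $q>1$.

As $\Phi$ is conformal and not constant, $r\not\equiv0$. So $r\cos\theta$ is a lowest eigenfunction with $m=1$. Hence $r>0$, and $r\cos\theta$ has nonzero gradient at the poles. It follows that $\Phi$ is an immersion. If $v\not\equiv0$, then $v$ is an eigenfunction of $\mu_2$, and the limit belongs to $\mathcal S_q$. If $v\equiv0$, the limit is the planar sphere, and $\mu_2=1$ means that $q=q_c$.

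\medskip\noindent\textbf{Step 4:} We count the solutions.

\medskip
Let $S\in\mathcal S_{q}$. We consider the minimal surface equation for the metrics \eqref{eq:Gq} on invariant normal graphs of class $\mathcal C^{2,\alpha}$ over $S$. By Step 2, its linearization is invertible. So $S$ extends to a locally unique smooth family of solutions, parametrized by the ratios near $q$. The zeros of $v$ are simple, so that these solutions again have the required type. Together with Step 3, this shows that $\#\mathcal S_q$ is finite and constant on each of the intervals $(1,q_c)$ and $(q_c,\infty)$.

By Step 3, $\mathcal S_q$ is empty for $q$ close to $1$, and hence for all $q<q_c$. It is also empty for $q=q_c$, since a solution at $q_c$ would extend to smaller ratios. Using Step 3 again, we see that all the elements of $\mathcal S_q$ converge to the planar sphere as $q\downarrow q_c$.

The planar sphere is totally geodesic for every $q$, with unit normal $\partial_v$. Its second variation is $\int|\nabla f|^2-\rho f^2$, where $\rho$ is its associated weight. At $q=q_c$, the invariant part of the kernel is spanned by the eigenfunction $f_2$ of $\mu_2$, which we take positive at the poles. Moreover, $\mu_2'(q_c)\neq0$ by Proposition \ref{prop:spheroid}. The theorem of Crandall and Rabinowitz \cite{CR} therefore applies. The nonzero invariant minimal graphs near the bifurcation point form a single smooth curve
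$$\eps\mapsto\big(q(\eps),\ \eps f_2+o(\eps)\big),\qquad q(0)=q_c .$$
Such a graph lies in $\mathcal S_{q(\eps)}$ exactly when $\eps>0$. In particular, $q(\eps)>q_c$ for $\eps>0$. If $q'(\eps)$ vanished for some small $\eps>0$, the derivative of the curve would give a nonzero invariant element of $\ker\mathcal A$, contrary to Step 2. So $q(\eps)$ is strictly increasing for small $\eps>0$. Hence $\#\mathcal S_q=1$ for $q$ slightly larger than $q_c$, and therefore for all $q>q_c$. This completes the proof of Theorem \ref{theo:spheres}. \qed

\section{Proof of Theorem \ref{theo:two}}\label{sec5}

We use the following existence result. It is a special case of the main theorem of \cite{P2}, whose gap hypothesis holds here because the functional is infinite on disconnected surfaces.

\begin{theo}[\cite{P2}, see also \cite{P3}]\label{theo:exist}
Let $p>0$ and $\tau>0$. The infimum of $\lb_1^{-p}+\tau\lb_2^{-p}$ over all metrics on $\Sp$ is attained by a metric $\rho g_0$, where $\rho$ is a weight. The zeros of $\rho$, if any, are conical singularities.
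\end{theo}

Replacing a weight $\rho$ by $\rho+\eps$ shows that this infimum is also the infimum over all weights. We next recall the standard derivation of the Euler--Lagrange equation.

\begin{lem}\label{lem:EL}
Let $\rho$ be a weight with $\lambda_1=1/q<\lambda_2=1$, and let $\alpha\in(0,1)$. Assume that for every $\varphi\in\mathcal C^\infty(\Sp)$, the right derivative at $s=0$ of
$$\alpha\log\lb_1(e^{s\varphi}\rho)+(1-\alpha)\log\lb_2(e^{s\varphi}\rho)$$
is nonpositive. Then $\rho$ is critical with ratio $q$.
\end{lem}

\begin{proof}
Let $m=\int\rho$, and let $U\in E_1$ satisfy $\int\rho U^2=1$. By first order perturbation theory, the assumption reads
$$\int\varphi\rho\Big(\frac1m-\alpha U^2\Big)\leq(1-\alpha)\max\Big\{\int\varphi\rho\,\psi^2:\ \psi\in E_2,\ \int\rho\psi^2=1\Big\}.$$
The convex hull of these functions $\psi^2$ is compact. By the Hahn--Banach theorem, $\frac1m-\alpha U^2$ belongs to $(1-\alpha)$ times this convex hull. After diagonalizing the resulting quadratic form, we get
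$$1=m\alpha U^2+|\Psi|^2,$$
where $\Psi\neq0$ has linearly independent components in $E_2$. It remains to set $u=\sqrt{qm\alpha}\,U$.
\end{proof}

\noindent\textbf{Step 1:} Properties of $g_q$ and $\Lambda$.

\medskip
By Proposition \ref{prop:spheroid} and Step 1 of Section \ref{sec4}, the metric $g_q$ has $\lambda_1=1/q$ and $\lambda_2=1$. By \eqref{eq:rho}, its area is $\Lambda(q)$. So it gives equality in \eqref{eq:two}.

By Theorem \ref{theo:spheres}, $\Lambda$ is continuous, and it is smooth away from $q_c$. Since $S_q$ is minimal, only the variation of the ambient metric \eqref{eq:Gq} contributes to the derivative of its area. Thus
\begin{equation}\label{eq:deriv}
q\,\Lambda'(q)=\int_{\Sp}|\nabla u|^2\in\big(0,\Lambda(q)\big)\qquad\text{for }q\neq q_c .
\end{equation}
Hence $\Lambda(q)$ increases and $\Lambda(q)/q$ decreases.

\medskip\noindent\textbf{Step 2:} Proof of \eqref{eq:two}.

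\medskip
Fix $q\geq1$ and $p>0$. By Theorem \ref{theo:exist}, there is a weight $\rho$ which minimizes
$$F_p=(q\lb_1)^{-p}+\lb_2^{-p}.$$
We claim that $\min\big(q\lb_1(\rho),\lb_2(\rho)\big)\leq\Lambda(q)$. Let $q'=\lambda_2(\rho)/\lambda_1(\rho)$. If $q'=1$, then $\lb_2(\rho)=\lb_1(\rho)\leq8\pi\leq\Lambda(q)$. If $q'>1$, Lemma \ref{lem:EL} applies to a multiple of $\rho$, with $\alpha=(q\lb_1)^{-p}/F_p$. By Proposition \ref{prop:sym} and Theorem \ref{theo:spheres}, $\rho g_0$ is then homothetic to $g_{q'}$. Step 1 now gives
$$\lb_2(\rho)=\Lambda(q')\leq\Lambda(q)\ \text{ if }q'\leq q,\qquad q\lb_1(\rho)=q\,\frac{\Lambda(q')}{q'}\leq\Lambda(q)\ \text{ if }q'\geq q .$$
This proves the claim.

It follows that $F_p\geq\Lambda(q)^{-p}$ for all metrics. For a metric with $\lambda_2/\lambda_1=q$, this means that $\lb_2\leq2^{1/p}\Lambda(q)$. Letting $p\to\infty$, we obtain \eqref{eq:two}. In particular, $\sup\Lambda=\sup_g\lb_2(g)$, and this supremum is $16\pi$ by \cite{Na,P1}.

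\medskip\noindent\textbf{Step 3:} The equality case.

\medskip
Let $g$ satisfy $\lambda_1=1/q$, $\lambda_2=1$ and $\Area(g)=\Lambda(q)$.

Assume first that $q\leq q_c$. Theorem \ref{theo:three} gives
$$\Lambda(q)=\Area(g)\leq2|\E(1/q,1,\lambda_3)|\leq2|\E(1/q,1,1)|=\Lambda(q).$$
The second inequality compares the boundaries of two nested convex bodies, and it is strict if $\lambda_3>1$. So $\lambda_3=1$, and the equality case of Theorem \ref{theo:three} shows that $g$ is isometric to $g_q$.

Assume now that $q>q_c$. By \eqref{eq:two}, $g$ maximizes $\log\lb_2-\log\Lambda(\lb_2/\lb_1)$. Hence the hypothesis of Lemma \ref{lem:EL} holds with $\alpha=q\Lambda'(q)/\Lambda(q)$, which lies in $(0,1)$ by \eqref{eq:deriv}. By Proposition \ref{prop:sym} and Theorem \ref{theo:spheres}, $g$ is isometric to $g_q$. The proof of Theorem \ref{theo:two} is complete. \qed

\begin{thebibliography}{KNPP}

\bibitem[BH]{BH} P. B\'erard and B. Helffer, \emph{Upper bounds on eigenvalue multiplicities for spheres and plane domains revisited}, arXiv:2202.06587.

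\bibitem[BP]{BP} R. G. Bettiol and P. Piccione, \emph{Nonplanar minimal spheres in ellipsoids of revolution}, arXiv:2111.14995.

\bibitem[Ch]{Ch} S.-Y. Cheng, \emph{Eigenfunctions and nodal sets}, Comment. Math. Helv. 51 (1976), 43--55.

\bibitem[CR]{CR} M. G. Crandall and P. H. Rabinowitz, \emph{Bifurcation from simple eigenvalues}, J. Funct. Anal. 8 (1971), 321--340.

\bibitem[DM]{DM} B. Daniel and P. Mira, \emph{Existence and uniqueness of constant mean curvature spheres in $\mathrm{Sol}_3$}, J. Reine Angew. Math. 685 (2013), 1--32.

\bibitem[EM]{EM} N. Ejiri and M. Micallef, \emph{Comparison between second variation of area and second variation of energy of a minimal surface}, Adv. Calc. Var. 1 (2008), 223--239.

\bibitem[HK]{HK} R. Haslhofer and D. Ketover, \emph{Minimal 2-spheres in 3-spheres}, Duke Math. J. 168 (2019), 1929--1975.

\bibitem[He]{He} J. Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris S\'er. A-B 270 (1970), A1645--A1648.

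\bibitem[HPS]{HPS} J. Hersch, L. E. Payne and M. M. Schiffer, \emph{Some inequalities for Stekloff eigenvalues}, Arch. Rational Mech. Anal. 57 (1975), 99--114.

\bibitem[HHN]{HHN} M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof and N. Nadirashvili, \emph{On the multiplicity of eigenvalues of the Laplacian on surfaces}, Ann. Global Anal. Geom. 17 (1999), 43--48.

\bibitem[Ka]{Ka} M. Karpukhin, \emph{Index of minimal spheres and isoperimetric eigenvalue inequalities}, Invent. Math. 223 (2021), 335--377.

\bibitem[KNPP]{KNPP} M. Karpukhin, N. Nadirashvili, A. V. Penskoi and I. Polterovich, \emph{An isoperimetric inequality for Laplace eigenvalues on the sphere}, J. Differential Geom. 118 (2021), 313--333.

\bibitem[Mo]{Mo} E. Morozov, \emph{Rotationally symmetric critical metrics for Laplace eigenvalues on tori in a conformal class}, arXiv:2601.19196.

\bibitem[Na]{Na} N. Nadirashvili, \emph{Isoperimetric inequality for the second eigenvalue of a sphere}, J. Differential Geom. 61 (2002), 335--340.

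\bibitem[P1]{P1} R. Petrides, \emph{Maximization of the second conformal eigenvalue of spheres}, Proc. Amer. Math. Soc. 142 (2014), 2385--2394.

\bibitem[P2]{P2} R. Petrides, \emph{Extremal metrics for combinations of Laplace eigenvalues and minimal surfaces into ellipsoids}, J. Funct. Anal. 285 (2023).

\bibitem[P3]{P3} R. Petrides, \emph{Laplace eigenvalues and non-planar minimal spheres into 3-dimensional ellipsoids}, arXiv preprint, 2023.

\bibitem[P4]{P4} R. Petrides, \emph{Isoperimetric inequalities involving Steklov eigenvalues on surfaces}, with an appendix by H. Matthiesen and R. Petrides, arXiv preprint, 2025.

\bibitem[Pi]{Pi} A. Pigazzini, \emph{The Kao--Lai--Osting conjecture for the second Laplace eigenvalue on Riemannian two-tori}, arXiv:2611.31024.

\bibitem[SU]{SU} J. Sacks and K. Uhlenbeck, \emph{The existence of minimal immersions of 2-spheres}, Ann. of Math. 113 (1981), 1--24.

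\bibitem[YY]{YY} P. C. Yang and S.-T. Yau, \emph{Eigenvalues of the Laplacian of compact Riemann surfaces and minimal submanifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 7 (1980), 55--63.

\end{thebibliography}

\end{document}
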